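\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cl}[lemma]{Claim}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The phase diagram of Gaussian random operators on the Bethe strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shamis proved that a weak GOE potential on the Bethe strip has some absolutely continuous spectrum in any given interval inside the $\ell^1$ spectrum of the unperturbed operator. We describe the spectrum at all energies and every coupling $\lambda>0$, for GOE and for diagonal Gaussian potentials: finitely many mobility edges, piecewise analytic in $\lambda$, separate purely absolutely continuous spectrum from pure point spectrum. For small $\lambda$ they lie within $O(\lambda^2)$ of the $\ell^1$ thresholds. Near a regular threshold there is exactly one mobility edge, and we compute it up to $O(\lambda^4)$.
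\end{abstract}
\maketitle

\section{Introduction}

Let $\mathcal T$ be the tree with root $0$ in which every vertex has $K\ge2$ children, and let $W\geq1$. We study the operator $H=H_\lambda$ on $\ell^2(\mathcal T\to\C^W)$ with blocks
\[
H(x,y)=\begin{cases}1,&x\sim y,\\ U(x)=A+\lambda V(x),&x=y,\\0,&\text{otherwise.}\end{cases}
\]
Here $\lambda>0$, and $A$ is a real symmetric matrix with eigenvalues $\nu_1,\dots,\nu_W$. The $V(x)$ are independent copies of a matrix $V$ of one of two kinds:
\begin{itemize}
\item[(G)] $V$ is drawn from the Gaussian Orthogonal Ensemble, $\E V_{jk}^2=1+\delta_{jk}$, and $A$ is arbitrary;
\item[(D)] $V$ is diagonal with independent standard Gaussian entries, and the graph of the non-zero off-diagonal entries of $A$ is connected.
\end{itemize}
Case (D) contains the Gaussian Anderson model on the product of $\mathcal T$ with any finite connected graph. We write $G(x,y;z)$ for the blocks of $(H-z)^{-1}$, and for $\epsilon$ of either sign we set
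\[
S_\epsilon=\{E\in\R\mid \min_k|E-\nu_k|\le K+1-\epsilon\}.
\]
Thus $S_0$ is the real $\ell^1$ spectrum of $H_0$.

We first recall what is known for $W=1$, $A=0$. A sharp transition was predicted in \cite{AAT}, and formal weak disorder computations go back to \cite{AT,MD}. For small $\lambda$, Klein \cite{Kl} proved pure absolute continuity for $|E|<2\sqrt K-\epsilon$, and Aizenman \cite{A} proved localization outside $S_{-\epsilon}$. Aizenman and Warzel \cite{AW} discovered resonant delocalization in $S_\epsilon$. They also gave a criterion for delocalization which complements the one for localization except on a critical set, whose size they left open. Drogin and Smart \cite{DS} showed that the spectrum in $S_\epsilon$ is purely absolutely continuous for small $\lambda$. Sharp mobility edges were obtained by Aggarwal and Lopatto \cite{AL}, following Bapst \cite{B}, for large $K$ and $\lambda$ of order $K\log K$.

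For $W>1$, Klein and Sadel \cite{KS} proved pure absolute continuity at weak disorder inside the intersection of the bands $[\nu_k-2\sqrt K,\nu_k+2\sqrt K]$. Our starting point is the theorem of Shamis \cite[Theorem~1]{Sh}: in case (G), an open interval $I\subset S_\epsilon$, $\epsilon>0$, contains some absolutely continuous spectrum when $\lambda$ is small. Purity and the case of diagonal disorder were left open there. For resonant delocalization on other graphs with loops, see \cite{BO}.

Our main result holds for all $K$, $W$ and $\lambda$.

\begin{thm}\label{thm:main}
Assume (G) or (D). For every $\lambda>0$ there is a non-random set $\Sigma_\lambda$, a union of finitely many bounded open intervals with disjoint closures, such that almost surely:
\begin{enumerate}
\item the spectrum of $H$ in $\Sigma_\lambda$ is purely absolutely continuous, and the matrix $\Im G(0,0;E+i0)$ is positive definite for almost every $E\in\Sigma_\lambda$;
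\item the spectrum of $H$ in $\R\setminus\Sigma_\lambda$ is pure point.
\end{enumerate}
The set $\Sigma_\lambda$ is empty for large $\lambda$. Off a set of $\lambda$ with no accumulation point in $(0,\infty)$, the number of intervals is locally constant and their endpoints are real analytic in $\lambda$.
\end{thm}

We call these endpoints \emph{mobility edges}. An energy $E_0$ is a \emph{threshold} if $\min_k|E_0-\nu_k|=K+1$. It is \emph{regular} if only one point of the spectrum of $A$ is nearest to it, and if, in case (D), this eigenvalue is simple. For generic $A$ all thresholds are regular.

\begin{thm}\label{thm:weak}
Assume (G) or (D). There are $\lambda_0,C>0$ such that for $0<\lambda<\lambda_0$
\begin{equation}\label{eq:window}
S_{C\lambda^2}\subset\Sigma_\lambda\subset S_{-C\lambda^2}.
\end{equation}
Within $C\lambda^2$ of a regular threshold $E_0$ there is exactly one mobility edge $E_c(\lambda)$. It is analytic on $(0,\lambda_0)$, and
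\begin{equation}\label{eq:edge}
E_c(\lambda)=E_0-\mathsf c\lambda^2+O(\lambda^4),\qquad
\mathsf c=\sum_{k=1}^W\sigma_k^2q_k+\frac{(m-1)(K^2+1)}{2(K^2+K+1)}\,q_1 .
\end{equation}
Here $(e_k)$ is a real orthonormal basis with $Ae_k=\nu_ke_k$, the vectors $e_1,\dots,e_m$ span the eigenspace nearest to $E_0$, and $\sigma_k^2=\E\langle Ve_1,e_k\rangle^2$. Also $q_k=\gamma_k/(1-\gamma_k^2)$, where $\gamma_k$ is the root of smaller modulus of $K\gamma^2-(\nu_k-E_0)\gamma+1$.
\end{thm}

This also decides whether one may take $\epsilon=0$ in the theorem of Shamis. The sign of $q_k$ is that of $\nu_k-E_0$. So in case (G), if consecutive eigenvalues of $A$ differ by less than $2(K+1)$, the closed set $S_0$ lies in $\Sigma_\lambda$ for small $\lambda$. On the other hand, for $A=\mathrm{diag}(0,a,\dots,a)$ with $a>2(K+1)$ and $W$ large, we have $\mathsf c>0$ at $E_0=K+1$. Then $S_0$ contains a localized interval of length of order $\lambda^2$. Thus the order $\lambda^2$ is optimal on both sides of \eqref{eq:window}.

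Theorems~\ref{thm:main} and~\ref{thm:weak} rest on the next two results. A \emph{real solution} at $E\in\R$ is a law $\mu$ on real symmetric matrices such that $(U-E-\sum_{l=1}^K\Gamma_l)^{-1}$ has law $\mu$ whenever $U,\Gamma_1,\dots,\Gamma_K$ are independent and $\Gamma_l\sim\mu$. In Section~\ref{s:prel} we attach to it a number $r>0$, the leading eigenvalue of a transfer operator. We call $\mu$ \emph{subcritical} if $Kr<1$ and \emph{critical} if $Kr=1$. Let $\Omega_\lambda$ be the set of energies that admit a subcritical solution.

\begin{thm}\label{thm:crit}
For every $\lambda>0$, only finitely many energies admit a critical solution. The set $\Omega_\lambda$ is open, it contains all large $|E|$, and its boundary points are among these energies. Assertions (1) and (2) of Theorem~\ref{thm:main} hold with $\Sigma_\lambda=\R\setminus\overline{\Omega_\lambda}$.
\end{thm}

\begin{thm}\label{thm:conc}
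Let $\gamma(z)$ be the value of $G(0,0;z)$ at $\lambda=0$. For $\delta>0$ and small $\lambda$,
\[
\PP\{\|G(0,0;z)-\gamma(z)\|>\delta\}\le\lambda^{3/2}\qquad\text{whenever }\Im z>0 .
\]
On $\{\|\gamma(z)\|\le\theta_0\}$, with $\theta_0<K^{-1/2}$ fixed, the bound improves to $e^{-c/\lambda^2}$.
\end{thm}

For $W=1$, the condition $Kr=1$ and the symmetry \eqref{eq:sym} below come from \cite{AAT}, real solutions and their transfer operators are used in \cite{B,AL}, and uniform concentration is the main estimate of \cite{DS}. The key step here is Lemma~\ref{l:stable}: even a critical solution is a strictly stable fixed point, so it continues analytically through the mobility edge. We do not use the delocalization criteria of \cite{AW,Sh}.

Two limitations remain. The proofs use that the potential is Gaussian. Also, at a threshold which is not regular we do not determine how many mobility edges lie in the window left by \eqref{eq:window}.

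\section{Preliminaries}\label{s:prel}

Let $\mathcal S$ be the space of real symmetric $W\times W$ matrices, and let $\mathcal V\subset\mathcal S$ be the support of $V$. Constants $C,c>0$ may depend on $K,W,A$ and on parameters fixed in the statement at hand. They are uniform for bounded $\lambda$, except in Proposition~\ref{p:T} and Section~\ref{s:crit}. The norm of a measure is its total variation.

\subsection{The recursion}
For $z=E+i\eta$ with $\eta>0$, let $\Gamma_x$ be the $xx$ block of the resolvent of $H$ restricted to $x$ and its descendants, and let $Y_x=\Im\Gamma_x$. Let $\mathcal N_x^+$ be the set of children of $x$. If $0=x_0,\dots,x_n=x$ is a path, put $|x|=n$ and $\Pi_x=\Gamma_{x_0}\cdots\Gamma_{x_{n-1}}$. The Schur complement formula gives
\begin{equation}\label{eq:rec}
\Gamma_x=\Big(U(x)-z-\sum_{y\in\mathcal N_x^+}\Gamma_y\Big)^{-1},\qquad G(0,x)=(-1)^{|x|}\Pi_x\Gamma_x .
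\end{equation}
Hence, if no vertex of a set $\mathcal A$ is an ancestor of another,
\begin{equation}\label{eq:Y}
Y_x=\Gamma_x\Big(\eta+\sum_{y\in\mathcal N_x^+}Y_y\Big)\Gamma_x^*,\qquad Y_0\ge\sum_{y\in\mathcal A}\Pi_yY_y\Pi_y^* .
\end{equation}
In the first identity $\Gamma_x$ and $\Gamma_x^*$ may be interchanged.

By Kolmogorov's extension theorem, a real solution also yields a family $(V(x),\Gamma_x)$ that satisfies the recursion with $z=E$. The data in disjoint subtrees and the potentials outside them are again independent. In this case we define $G(0,x)$ by \eqref{eq:rec}.

The children of $x_j$ other than $x_{j+1}$ are its \emph{side children}. In both settings
\[
\Gamma_{x_j}=(\Xi_j-\Gamma_{x_{j+1}})^{-1},\qquad \Xi_j=B_j+\lambda V(x_j),\qquad B_j=A-z-\sum_{y\text{ side child of }x_j}\Gamma_y ,
\]
and $\Xi_0,\dots,\Xi_{n-1}$ are i.i.d.\ and independent of $\Gamma_{x_n}$.

For a matrix $M$ with $\Im M\le0$ one has $\mathrm{mes}\{t\in\R\mid\|(M+t)^{-1}\|>u\}\le C/u$ by \cite[Lemma~3.1]{AENSS}, and $\int\tr\Im(M+t)^{-1}dt\le C$. Here $C$ depends only on the size of $M$. Since $\tr V$ is Gaussian and independent of the traceless part of $V$, we get for $a\ge0$
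\begin{equation}\label{eq:weg}
\begin{gathered}
\PP\{\|(M+\lambda V)^{-1}\|>u,\ \|V\|\ge a\}\le \frac{Ce^{-ca^2}}{\lambda u},\\
\E(1+\|V\|)^2\|\Im(M+\lambda V)^{-1}\|\le C/\lambda .
\end{gathered}
\end{equation}
The same holds for a direct sum of boundedly many independent copies of $V$. In particular the laws of the $\Gamma_x$ form a tight family, and real solutions exist at every $E$ by the Schauder--Tychonoff theorem.

The matrix $\gamma=\gamma(z)$ is a function of $A$. Its eigenvalues solve $K\gamma_k^2-(\nu_k-z)\gamma_k+1=0$ and are continuous up to $\eta=0$. The moduli $|\gamma_k|$ decrease in $\eta$ and are at most $K^{-1/2}$, with equality only for real $z$ with $|z-\nu_k|\le2\sqrt K$. Moreover, $\|\gamma(E)\|-1/K$ has the sign of $K+1-\min_k|E-\nu_k|$, and the two are comparable near the thresholds. Put $\xi=A-z-(K-1)\gamma=\gamma+\gamma^{-1}$.

\begin{cl}\label{cl:chain}
Given $\theta_0<\theta<1$, there are $\delta_1,C>0$ with the following property. Let $\|\gamma\|\le\theta_0$, and let $\|\gamma\|\,\|\Xi_j-\xi\|\le\delta\le\delta_1$ for $j<n$. Then the block Jacobi matrix with diagonal $\Xi_0,\dots,\Xi_{n-1}$ has an inverse $\hat G$, and
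\[
\|\hat G(0,n-1)\|\le C\theta^n,\qquad\|\hat G(0,0)-\gamma\|\le C(\delta+\theta^{2n}).
\]
With $R_{x_n}=(\Gamma_{x_n}^{-1}-\hat G(n-1,n-1))^{-1}$,
\begin{equation}\label{eq:chain}
G(0,x_n)=-\hat G(0,n-1)R_{x_n},\qquad \Gamma_0=\hat G(0,0)-G(0,x_n)\hat G(n-1,0).
\end{equation}
\end{cl}

\begin{proof}
If all $\Xi_j=\xi$, then for $i\le j$
\[
\hat G(i,j)=\gamma(-\gamma)^{j-i}\frac{(1-\gamma^{2i+2})(1-\gamma^{2n-2j})}{(1-\gamma^2)(1-\gamma^{2n+2})}.
\]
The general case follows from the Neumann series in the submultiplicative norm $\sup_i\sum_j\theta^{-|i-j|}\|M(i,j)\|$. The identities are the Schur complement formula.
\end{proof}

For $n=0$ we put $R_0=\Gamma_0$. The bound \eqref{eq:weg} applies to $R_x$ as a function of $V(x)$. The next claim is a form of the fractional moment method \cite{AM,A}.

\begin{cl}\label{cl:fm}
Let $0<s<1$ and $|x|=n$. Then $\E\|G(0,x)\|^s\le(C\lambda^{-s})^{n+1}$ for all $\lambda>0$. If $\|\gamma\|\le\theta_0<\theta<1$ and $p=\PP\{\|\gamma\|\,\|\Xi_0-\xi\|>\delta_1\}$, then
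\[
\E\|G(0,x)\|^s\le C\lambda^{-s}\theta^{sn}(1+C\lambda^{-s}p^{1-s})^n .
\]
\end{cl}

\begin{proof}
For the first bound, integrate over $V(x_0),V(x_1),\dots$ in this order. For the second, fix the set of indices $j<n$ at which $\|\gamma\|\,\|\Xi_j-\xi\|>\delta_1$. Cut the product $\Gamma_{x_0}\cdots\Gamma_{x_n}$ after each of them. By Claim~\ref{cl:chain}, a piece $\Gamma_{x_i}\cdots\Gamma_{x_j}$ has norm at most $C\theta^{j-i}\|R_{x_j}\|$, where $R_{x_j}$ is computed in the subtree of $x_i$. Integrate over the exceptional $\Xi_j$ in increasing order of $j$. By \eqref{eq:weg}, each gives a factor $C\lambda^{-s}p^{1-s}$, and the last piece gives $C\lambda^{-s}$. Then sum over the sets of indices.
\end{proof}

\subsection{Transfer matrices}
Let $\Sp=\Sp(2W,\R)$ and
\[
g(\Xi)=\begin{pmatrix}0&1\\-1&\Xi\end{pmatrix},\qquad g_n=g(\Xi_0)\cdots g(\Xi_{n-1}).
\]
In case (D), call a complex symmetric matrix \emph{admissible} if the graph of its non-zero off-diagonal entries is connected. In case (G) every complex symmetric matrix is admissible. Admissibility is an open condition. The matrix $\xi$ is admissible: since $|\gamma_k|<1$, distinct $\nu_k$ give distinct eigenvalues of $\xi$, so $A$ is a polynomial in $\xi$.

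The Lie algebra computation in the next lemma follows Goldsheid and Margulis \cite{GM}.

\begin{lemma}\label{l:gen}
Let $n_0=3\dim\Sp$.
\begin{enumerate}
\item For admissible $B_1,\dots,B_{n_0}$, the map $(V_j)\mapsto\prod_jg(B_j+V_j)$ on $\mathcal V^{n_0}$ has Zariski dense image in $\Sp(2W,\C)$. For real $B_j$ it is therefore a submersion into $\Sp$ almost everywhere.
\item For real admissible $B$ there is $n_1$ such that the sets of products of $kn_1$ matrices $g(B+V)$, $V\in\mathcal V$, increase with $k$ and exhaust $\Sp$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $g(B+V)=\left(\begin{smallmatrix}1&0\\V&1\end{smallmatrix}\right)g(B)$. Change one factor of $\mathsf h=g(B_1)g(B_2)g(B_3)$ in this way, obtaining $\mathsf h'$. The matrices $\mathsf h'\mathsf h^{-1}$ form three unipotent groups. Conjugate them by $g(B_1)^{-1}$, and identify $\mathfrak{sp}$ with quadratic forms in canonical coordinates $(a,b)$. Their Lie algebras then consist of the forms
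\[
\langle b,Vb\rangle,\qquad\langle a,Va\rangle,\qquad\langle b-B_2a,V(b-B_2a)\rangle\qquad(V\in\mathcal V).
\]
In case (G) the first two generate $\mathfrak{sp}$. In case (D) they generate an algebra containing the Cartan subalgebra spanned by the $a_jb_j$. The algebra generated by all three is thus spanned by monomials. It contains $a_j^2$, $b_j^2$, and $b_ja_k$ whenever $(B_2)_{jk}\ne0$. By connectedness it is $\mathfrak{sp}$.

(1) Let $\mathcal Z_k$ be the Zariski closure of the products of the first $k$ factors. It is irreducible. If $\dim\mathcal Z_{k+3}=\dim\mathcal Z_k$, then $\mathcal Z_k\mathsf h=\mathcal Z_{k+3}$ for every product $\mathsf h$ of the next three factors. So $\mathcal Z_k$ is right invariant under three groups as above, and is the whole group. Otherwise the dimension increases.

(2) Let $b_1,\dots,b_l$ be the distinct eigenvalues of $B$. For scalars $b,d_j,u$, the expression $u^{l}\tr\prod_{j=1}^l g(b+d_j)g(b+1/u)$ is a polynomial, equal to $\prod_j(b+d_j)$ at $u=0$. By the implicit function theorem, for small $u\ne0$ there are $d_j$ near $-b_j$ for which it vanishes at $b=b_1,\dots,b_l$. The corresponding product with $B$ in place of $b$ has square $-1$. So the identity is a product of $n_1=8l$ factors. Changing one of its first three factors, we see that the products of length $n_1$ contain three groups which generate $\Sp$.
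\end{proof}

We shall combine (1) with the following fact. If $Q$ ranges over a compact set of non-zero polynomials of bounded degree on $\mathcal V^n$, then for some $C$, uniformly in $Q$,
\begin{equation}\label{eq:poly}
\PP\{|Q(\lambda V_1,\dots,\lambda V_n)|\le\lambda^C\}\to0\qquad(\lambda\to0).
\end{equation}
Indeed, the largest coefficient of $Q(\lambda\,\cdot)$ is at least $c\lambda^{\deg Q}$, and normalized polynomials form a compact set of almost everywhere non-zero functions.

Let $\mathcal L$ be the compact manifold of Lagrangian subspaces of $(\R^{2W},\omega)$, and let $d$ be the norm distance between orthogonal projections. We embed $\mathcal S$ densely in $\mathcal L$ by $\Gamma\mapsto\{(\Gamma a,a)\}$. A \emph{covector} is a non-zero linear functional $v$ on some $\Lambda\in\mathcal L$, and $|v|$ is its Euclidean norm. The group $\Sp$ acts transitively on covectors by $gv=v\circ g^{-1}$. Write $(\Gamma,w)$ for the covector $(\Gamma a,a)\mapsto\langle w,a\rangle$. Then
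\begin{equation}\label{eq:cov}
|(\Gamma,w)|=\|(\Gamma+i)^{-1}w\|,\qquad g(\Xi)(\Gamma,w)=(\Gamma^+,\Gamma^+w),\quad\Gamma^+=(\Xi-\Gamma)^{-1}.
\end{equation}
For a real solution, therefore, $g_n(\Gamma_x,w)=(\Gamma_0,\Pi_xw)$.

Covectors have a second description. Let $\Lambda'$ be isotropic of dimension $W-1$. The plane $(\Lambda')^\omega/\Lambda'$ is Euclidean, with area form $\omega$. A non-zero vector $u$ in it corresponds to the covector $v$ on $\Lambda'+\R u$ with kernel $\Lambda'$ and $v(u)=1$, and $|v|=1/\|u\|$. A matrix $g\in\Sp$ induces an area preserving map $\hat g$ from the plane of $\Lambda'$ to that of $g\Lambda'$, and $gv$ corresponds to $\hat gu$.

\subsection{The transfer operator}
Given $\lambda$, $E\in\R$ and any law $\pi$ on $\mathcal S$, let the $\Xi_j$ be independent copies of
\begin{equation}\label{eq:Xi}
\Xi=B+\lambda V,\qquad B=A-E-\sum_{l=1}^{K-1}(A-E+\lambda V_l-X_l)^{-1},
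\end{equation}
where $X_l\sim\pi$ and all variables are independent. A real solution $\mu$ corresponds to $\pi=\mu^{*K}$. Define
\[
Z_0=i,\qquad Z_{j+1}=(\Xi_j-Z_j)^{-1},\qquad\tau_n=\|(\Im Z_n)^{1/2}(Z_n+i)^{-1}\|\le1 .
\]

\begin{lemma}\label{l:avg}
Let $E$ be bounded and $|v|=1$, and condition on all the matrices $X_l$. Then $\E|g_1v|^2\le C/\lambda$. If we also condition on $\Xi_0,\dots,\Xi_{n-1}$, then
\[
\E|g_{n+2}v|^2\le C/\lambda,\qquad\PP\{|g_{n+2}v|>u\tau_n\}\le C/(\lambda u).
\]
\end{lemma}

\begin{proof}
By Fatou's lemma we may take $v=(\Gamma,w)$. Consider the block Jacobi matrix on sites $1,\dots,k$ with diagonal $\Xi_n,\dots,\Xi_{n+k-1}$. Subtract $Z=Z_n$ at site $1$ and $\Gamma$ at site $k$, and let $\mathcal R$ be the inverse. Then
\begin{equation}\label{eq:ward}
|g_{n+k}v|^2=\|(\Im Z)^{1/2}\mathcal R(1,k)w\|^2=\langle w,\Im\mathcal R(k,k)w\rangle .
\end{equation}
Indeed, the second equality is the resolvent identity. The first follows from \eqref{eq:cov} when $n=0$, and $\mathcal R(k,k)$ does not change when the first site is eliminated by a Schur complement.

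Restore the side children in \eqref{eq:Xi} as additional sites. Let $\mathcal H$ be the resulting real symmetric matrix before $Z$ and $\Gamma$ are subtracted, and keep the name $\mathcal R$ for the enlarged inverse. The rows of $\mathcal H$ at sites $1,\dots,k$ are bounded by $C(1+\|V\|)$, where $V$ is now the direct sum of the potentials involved. Also $\|(\Im Z)^{1/2}\mathcal R(1,\cdot)\|^2=\|\Im\mathcal R\|$. For $n=0$ and $k=1$ we have $\mathcal R(1,1)(\Gamma+i)=(\mathcal R\mathcal H-1)(1,1)$. For $k=2$,
\begin{align*}
\mathcal R(1,2)(\Gamma+i)&=\big(\mathcal R(\mathcal H+i)\big)(1,2),\\
(Z+i)\mathcal R(1,2)(\Gamma+i)&=\big((\mathcal H+i)\mathcal R(\mathcal H+i)-\mathcal H\big)(1,2).
\end{align*}
Since $\|(\Gamma+i)^{-1}w\|=1$, these three identities and \eqref{eq:weg} give the three bounds.
\end{proof}

For $0<s<2$ let $T_sf(v)=\E f(g_1v)$. This operator acts on continuous functions of covectors that are positively homogeneous of degree $s$, with the supremum norm on $\{|v|=1\}$. Let $r(s)$ be its spectral radius, and put $r=r(1)$. Let $\rho_n$ be the law of $g_n$.

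\begin{prop}\label{p:T}
\begin{enumerate}
\item The law $\rho_{n_0}$ is absolutely continuous on $\Sp$. It is norm continuous in $(\lambda,E,\pi)$, with the weak topology on $\pi$. For some $n_1$, the supports of $\rho_{kn_1}$ increase to $\Sp$.
\item The number $r(s)$ is a simple isolated eigenvalue of $T_s$ with a positive even eigenfunction. Hence $\E|g_nv|^s\asymp r(s)^n|v|^s$. It is analytic in $(s,\lambda,E,\pi)$, with the norm topology on $\pi$.
\item We have
\begin{equation}\label{eq:sym}
r(s)=r(2-s),\qquad r=\min_sr(s),\qquad r'(1)=0 .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
(1) The matrix $B$ is a rational function of the traces of the $V_l$, and tends to $A-E$ as they tend to infinity. So $B$ is almost surely admissible, and $A-E+\mathcal V$ lies in the support of $\Xi$. Apply Lemma~\ref{l:gen}. Given admissible $B_j$, the law of $g_{n_0}$ is norm continuous in $\lambda$ and the $B_j$, as one sees by changing variables near the points of submersion. The law of $B$ is weakly continuous in $(\lambda,E,\pi)$, so the continuity of $\rho_{n_0}$ follows.

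(2) By Lemma~\ref{l:avg}, the variables $|g_nv|^s$, $|v|=1$, are uniformly integrable. So $T_s$ is bounded, and $T_s^{n_0}$ is a norm limit of operators $f\mapsto\int f(g\,\cdot)\varphi(g)\,dg$ with $\varphi\in C_c(\Sp)$. These are compact. By (1), $T_s$ is irreducible. The Krein--Rutman theorem for irreducible positive operators with a compact power gives the eigenvalue and the eigenfunction, which is even by uniqueness.

Take the matrices $\lambda V-E$ and $\lambda V_l-E$ in $\mathcal V$ as variables of integration. Their density is analytic in $(\lambda,E)$. Its ratio to the density at a fixed real point is bounded in any given $L^p$ for nearby complex parameters. By Lemma~\ref{l:avg} and H\"older's inequality, $T_s$ is analytic in $(s,\lambda,E)$ and is a bounded polynomial in $\pi$. A simple isolated eigenvalue inherits this analyticity.

(3) The map $u\mapsto\hat gu/\|\hat gu\|$ of unit circles has Jacobian $\|\hat gu\|^{-2}$, and $\hat g^{-1}$ has the same singular values as $\hat g$. So $\|\hat gu\|^{-s}$ and $\|\hat gu\|^{s-2}$ have the same average over the unit circle. Take $g=g_n$ and use (2) to get the symmetry. The rest follows because $\log r(s)$ is convex.
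\end{proof}

For a real solution and a unit vector $w$ we have $\E\|\Pi_x\|^s\ge\E|g_n(\Gamma_x,w)|^s\ge c\,r(s)^n$. Claim~\ref{cl:fm} therefore gives, in its notation,
\begin{equation}\label{eq:rbound}
r\le C\lambda^{-s},\qquad r\le\theta^s(1+C\lambda^{-s}p^{1-s}).
\end{equation}

\section{Proof of Theorems~\ref{thm:crit} and~\ref{thm:main}}\label{s:crit}

\begin{lemma}\label{l:sub}
A subcritical solution at $E$ is the law of $G(0,0;E+i0)$, and is thus unique. If it exists, then almost surely $\sup_{\eta>0}\sum_x\|G(0,x;E+i\eta)\|^2<\infty$.
\end{lemma}

\begin{proof}
Choose $s<1$ with $Kr(s)<1$. By \eqref{eq:cov}, $\sum_x\E\|(\Gamma_0+i)^{-1}\Pi_x\|^s<\infty$. So $\Psi(x)=(-1)^{|x|}(\Pi_x\Gamma_x)^T$ is almost surely square summable. By the recursion, $(H-E)\Psi=\iota$, where $\iota$ embeds $\C^W$ at the root. Hence $\|(H-z)^{-1}\iota\|\le\|\Psi\|$, and as $\eta\to0$
\[
G(0,0;z)=\Psi^*(H-E)^2(H-z)^{-1}\Psi\to\Psi^*(H-E)\Psi=\Gamma_0 .\qedhere
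\]
\end{proof}

The next lemma is our form of resonant delocalization; compare \cite[Theorem~2.5]{AW}. The resonances enter through \eqref{eq:sym}.

\begin{lemma}\label{l:super}
If $G(0,0;E+i0)$ exists and is real almost surely, then its law is a real solution with $Kr\le1$.
\end{lemma}

\begin{proof}
The law is a real solution by \eqref{eq:rec}. Suppose that $Kr>1$. We first find $l$ such that
\begin{equation}\label{eq:branch}
K^l\,\PP\{|g_lv|>2|v|\}\ge3\qquad\text{for all }v .
\end{equation}
Let $|v|=1$ and $\epsilon>0$. Since $r'(1)=0$, for small $u>0$ we have
\[
\E\big[|g_nv|;\ |\log|g_nv||>\epsilon n\big]\le Ce^{-u\epsilon n}r(1+u)^n=o(r^n).
\]
Hence $\PP\{|g_nv|\ge e^{-\epsilon n}\}\ge cr^ne^{-\epsilon n}$ for large $n$. By Proposition~\ref{p:T}(1) and compactness, there are $k$ and $c_1>0$ with $\PP\{|g_kv|>e|v|\}\ge c_1$ for all $v$. For $l=n+k(\lceil\epsilon n\rceil+1)$, the left side of \eqref{eq:branch} is at least $c(Kre^{-\epsilon}c_1^\epsilon)^n$. This is large if $\epsilon$ is small and $n$ is large.

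Now let $\Gamma_x,\Pi_x$ denote the values at $E+i0$, and let a superscript $\eta$ denote the values at $E+i\eta$. Put $\mathsf y_x=\|(\Gamma_x+i)^{-1}(Y_x^\eta)^{1/2}\|>0$. There is a real vector $w_x$, determined by the subtree of $x$, such that $w_xw_x^T\le Y_x^\eta$ and $v_x=(\Gamma_x,w_x)$ has norm $\mathsf y_x$. By \eqref{eq:Y}, for $|x|=l$,
\[
\mathsf y_0\ge\|(\Gamma_0+i)^{-1}\Pi_x^\eta w_x\|\ge|g_lv_x|-\|\Pi_x^\eta-\Pi_x\|\,\|\Gamma_x+i\|\,\mathsf y_x .
\]
The coefficient of $\mathsf y_x$ tends to zero almost surely as $\eta\to0$.

Let $p=K^{-2l}$, and choose $t=t(\eta)>0$ with $\PP\{\mathsf y_0>t\}\le p\le\PP\{\mathsf y_0\ge t\}$. Choose events $\mathcal B_x\subset\{\mathsf y_x\ge t\}$ of probability $p$, each determined by the subtree of $x$. For $|x|=l$ they are independent, and the matrix $g_l$ along the path to $x$ is independent of $(\mathcal B_x,v_x)$. Apply inclusion--exclusion to the events $\mathcal B_x\cap\{|g_lv_x|>2\mathsf y_x\}$. This gives
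\[
p\ge\PP\{\mathsf y_0>t\}\ge3p-K^{2l}p^2-o(1)=2p-o(1),
\]
a contradiction.
\end{proof}

Let $\Phi_{\lambda,E}\pi$ be the law of $(A-E+\lambda V-X)^{-1}$ with $X\sim\pi$. As a linear operator on finite complex measures on $\mathcal S$, it is analytic in $(\lambda,E)$. Real solutions are the probability measures fixed by $\mu\mapsto\Phi_{\lambda,E}(\mu^{*K})$. The derivative of this map at a real solution is $K\mathsf P$, where $\mathsf P\beta=\E(g_1)_*\beta$.

Since $\rho_{n_0}\in L^1(\Sp)$, the law of $g_{n_0}\Lambda$ is norm continuous in $\Lambda\in\mathcal L$. So $\mathsf P^{n_0}$ is compact, and it takes weakly convergent sequences to norm convergent ones. Together with tightness, Proposition~\ref{p:T}(1) and the identity $\mu=\mathsf P^{n_0}\mu$, this shows:
\begin{equation}\label{eq:compact}
\text{real solutions with $(\lambda,E)$ in a compact set form a norm compact set.}
\end{equation}

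The following argument studies the motion of pairs of points, in the spirit of the endogeny criterion of \cite{Wa}.

\begin{lemma}\label{l:stable}
Let $\mu$ be a real solution with $Kr\le1$. Then $K\mathsf P$ has spectral radius less than one on measures of total mass zero. Consequently $\mu$ continues to a family of real solutions which is analytic in $(\lambda,E)$ and contains all nearby real solutions.
\end{lemma}

\begin{proof}
Call $\Lambda,\tilde\Lambda\in\mathcal L$ adjacent if $\Lambda'=\Lambda\cap\tilde\Lambda$ has dimension $W-1$. Write $\Lambda=\Lambda'+\R u$ and $\tilde\Lambda=\Lambda'+\R\tilde u$, and let $v,\tilde v$ be the corresponding covectors. Then $d(\Lambda,\tilde\Lambda)=|\omega(u,\tilde u)|\,|v|\,|\tilde v|$. With $h$ the eigenfunction of $T_1$, put
\[
D(\Lambda,\tilde\Lambda)=\big(|\omega(u,\tilde u)|\,h(v)h(\tilde v)\big)^{1/2}\asymp d(\Lambda,\tilde\Lambda)^{1/2}.
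\]
Let $D_n,d_n$ be the values at $(g_n\Lambda,g_n\tilde\Lambda)$. Since $\omega$ is invariant, the Cauchy--Schwarz inequality gives $\E D_n\le r^nD$. So $a_n=K^n\E D_n$ is non-increasing.

Equality in Cauchy--Schwarz would make $h(gv)/h(g\tilde v)$ constant on the support of $\rho_n$. But this ratio is unbounded on $\Sp$, since some $g$ sends $(u,\tilde u)$ to $(tu,\tilde u/t)$ for any $t>0$. By Proposition~\ref{p:T}(1), $a_n<a_0$ for large $n$.

Fix $\epsilon>0$. Adjacent pairs with $d\ge\epsilon$ form a compact set on which each $a_n$ is continuous. So there are $k$ and $c>0$ such that $a_k\le a_0-c1_{d\ge\epsilon}$ for all adjacent pairs. By the Markov property,
\[
cK^n\PP\{d_n\ge\epsilon\}\le a_n-a_{n+k}\to0,\qquad K^n\E[d_n;\,d_n<\epsilon]\le C\sqrt\epsilon .
\]
Thus $K^n\E d_n\to0$, and this sequence is bounded uniformly over the pairs. Both facts extend to all pairs in $\mathcal S$, since a symmetric matrix is a sum of at most $W$ symmetric matrices of rank one.

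Suppose that $K\mathsf P\beta=\zeta\beta$, where $|\zeta|\ge1$ and $\beta$ has mass zero. For Lipschitz $f$ and fixed $\Lambda_0\in\mathcal S$,
\[
\Big|\int f\,d\beta\Big|\le C\int K^n\,\E\,d(g_n\Lambda,g_n\Lambda_0)\,|\beta|(d\Lambda)\to0 .
\]
So $\beta=0$. Since $\mathsf P^{n_0}$ is compact, the first assertion follows.

In an equivalent norm, the map $\mu\mapsto\Phi_{\lambda,E}(\mu^{*K})$ therefore contracts a small ball of measures of mass one, uniformly for nearby complex $(\lambda,E)$. Its fixed point is analytic. For real parameters it is a limit of probability measures.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
As $|E|\to\infty$, we have $\|\gamma\|\to0$ while $\Xi_0-\xi$ stays tight. By \eqref{eq:rbound}, all real solutions are subcritical for large $|E|$, locally uniformly in $\lambda$. By Lemma~\ref{l:stable}, the set $\Omega=\{(\lambda,E)\mid E\in\Omega_\lambda\}$ is open. By \eqref{eq:compact}, subcritical solutions accumulate at critical ones as we approach a boundary point of $\Omega$.

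For fixed $\lambda$ the critical pairs $(E,\mu)$ form a compact set. Suppose that it is infinite, and take an accumulation point with the largest $E$. Along the analytic family through this point, $Kr-1$ has a non-isolated zero, so it vanishes identically near $E$. This contradicts maximality, and the assertions on $\Omega_\lambda$ are proved.

\smallskip\noindent\textbf{Point spectrum.}
Apply Lemma~\ref{l:sub} to the subtrees rooted at level $|x|+1$. Since every block of $G$ has finite boundary values almost everywhere, we get $\sup_\eta\sum_y\|G(x,y;E+i\eta)\|^2<\infty$ for almost every $E\in\Omega_\lambda$, almost surely. The Simon--Wolff theorem \cite{SW} states that if $\sup_\eta\|(H-E-i\eta)^{-1}\varphi\|<\infty$ for almost every $E$ in an interval, then for almost every $t$ the spectral measure of $\varphi$ for $H+t\varphi\varphi^*$ is pure point there. Each diagonal entry of $V(x)$ is Gaussian and independent of all other entries. So $H$ is pure point in $\Omega_\lambda$, and hence in $\overline{\Omega_\lambda}$.

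\smallskip\noindent\textbf{Absolutely continuous spectrum.}
For almost every $E\in\Sigma_\lambda$, all real solutions have $Kr>1$ and all $\Gamma_x(E+i0)$ exist almost surely. Fix such an $E$, and let $\mathcal K_x=\ker Y_x\subset\C^W$. The $\Gamma_x$ are invertible by \eqref{eq:rec}, and \eqref{eq:Y} gives $\Gamma_x\mathcal K_x=\bigcap_{y\in\mathcal N^+_x}\mathcal K_y$.

All the $\dim\mathcal K_x$ have the same law, so the independent subspaces $\mathcal K_y$ coincide almost surely. They therefore equal a non-random subspace $\mathcal K$, which is invariant under all $\Gamma_x$. By \eqref{eq:rec}, it is invariant under $A+\mathcal V$, so it is $\{0\}$ or $\C^W$. Lemma~\ref{l:super} excludes $\C^W$. Hence $Y_x>0$.

For purity we use spectral averaging, as in \cite[Proposition~2.2]{AW}. Let $y$ be a child of $x$. If $\Gamma_y(E+i0)$ exists and $Y_y>0$, then $G(x,x;E+i\eta)$ is bounded as $\eta\to0$. So in $\Sigma_\lambda$ the singular part of the spectral measure at $x$ is carried by a Lebesgue null set that does not depend on $V(x)$. By \eqref{eq:weg}, the average of this spectral measure over $V(x)$ is absolutely continuous. The singular part thus vanishes almost surely.
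\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only the dependence on $\lambda$ remains. By \eqref{eq:rbound}, $\Omega_\lambda=\R$ for large $\lambda$. Fix $\lambda_1>0$. By \eqref{eq:compact}, the critical solutions with $\lambda$ near $\lambda_1$ lie on the analytic families through the finitely many critical solutions at $\lambda_1$. On each family, $Kr-1$ is not identically zero for $\lambda=\lambda_1$.

By the Weierstrass preparation theorem and Puiseux's theorem, on each side of $\lambda_1$, and close to it, the critical energies form finitely many disjoint analytic graphs over $\lambda$. Each region between these graphs avoids $\partial\Omega$. It is therefore contained in $\Omega$ or disjoint from it, and the assertion follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:conc}}

Put $F(\delta)=\PP\{\|\Gamma_0-\gamma\|>\delta\}$, and define $\bar F(\delta)$ in the same way with $\ge$. As functions of $z$, these are respectively lower and upper semicontinuous. It suffices to bound $F(\delta_0)$ for small $\delta_0$.

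Let $\|\gamma\|\le\theta_0<\theta<1$, and take $\delta$ small in terms of $\delta_0,\theta_0,\theta$. Call $x$ \emph{defective} if $\|\Gamma_x-\gamma\|>\delta$. Call it a \emph{junction} if it has at least two defective children or if $\lambda\|V(x)\|>\delta$. Walk away from the root, moving to the defective child if there is one and to the first child otherwise. Stop at the first junction or at level $n$.

Before we stop, $\|\Xi_j-\xi\|\le K\delta$. If $\|\Gamma_0-\gamma\|\ge\delta_0$, Claim~\ref{cl:chain} shows that at every vertex $x_j$ of the walk
\begin{equation}\label{eq:large}
1+\|R_{x_j}\|\ge c\theta^{-2j},\qquad1+\|G(0,x_j)\|\ge c\theta^{-j}.
\end{equation}
Let $\mathcal E_n$ be the event that some path of length $n$ satisfies $\|\Xi_j-\xi\|\le K\delta$ and \eqref{eq:large} throughout. We sum over the vertex $x$ at which the walk stops, and apply \eqref{eq:weg} to $V(x)$. This gives
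\begin{equation}\label{eq:boot}
\begin{gathered}
\bar F(\delta_0)\le\frac C\lambda\big(F(\delta)^2+e^{-c/\lambda^2}\big)\sum_{j<n}(K\theta^2)^j+\PP(\mathcal E_n),\\
\PP(\mathcal E_n)\le C\lambda^{-1}(K\theta^2)^n .
\end{gathered}
\end{equation}

\subsection{Away from the bands}
Let $\theta_0<\theta<K^{-1/2}$. By \eqref{eq:rec},
\begin{equation}\label{eq:contr}
\|\Gamma_x-\gamma\|\le\theta^2\Big(\lambda\|V(x)\|+\sum_{y\in\mathcal N_x^+}\|\Gamma_y-\gamma\|\Big)
\end{equation}
whenever the bracket is small. Iterating this a bounded number of times gives $F(\delta)\le C(F(\delta_0)+e^{-c/\lambda^2})$. Letting $n\to\infty$ in \eqref{eq:boot}, we get
\[
\bar F(\delta_0)\le C\lambda^{-1}\big(F(\delta_0)^2+e^{-c/\lambda^2}\big).
\]
In particular, for small $\lambda$,
\begin{equation}\label{eq:impl}
F(\delta_0)\le\lambda^{3/2}\quad\Longrightarrow\quad\bar F(\delta_0)\le\tfrac12\lambda^{3/2}.
\end{equation}
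Now $F(\delta_0)=0$ for large $\eta$. By semicontinuity, the bound $F(\delta_0)\le\lambda^{3/2}$ persists as $\eta$ decreases, as long as $\|\gamma\|\le\theta_0$. The quadratic inequality then improves it to $e^{-c/\lambda^2}$.

\subsection{Near the bands}
Fix $E_1\in\R$ with $\|\gamma(E_1)\|=K^{-1/2}$, and a small $\delta_0$. We shall prove \eqref{eq:impl} for $z$ near $E_1$ and small $\lambda$. This suffices: the previous case starts the continuity argument at a fixed height $\eta>0$, and finitely many such neighborhoods cover the bands. So assume that $F(\delta_0)\le\lambda^{3/2}$.

\begin{cl}\label{cl:var}
For every $\delta>0$, if $z$ is close enough to $E_1$ and $\lambda$ is small, then $F(\delta)\le C\lambda^{3/2}$.
\end{cl}

\begin{proof}
Let $\tilde\Gamma_x=\Gamma_x$ if $\|\Gamma_x-\gamma\|\le\delta_0$, and $\tilde\Gamma_x=\gamma$ otherwise. Replace $\lambda V(0)$ by $0$ if its norm exceeds $\delta_0$. These bounded variables satisfy \eqref{eq:rec} at the root, outside an event of probability $C\lambda^{3/2}$. On the relevant set, inversion has Lipschitz constant $1/K+O(\delta_0)$ in the Hilbert--Schmidt norm. Hence
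\[
\mathrm{Var}\,\tilde\Gamma_0\le(1/K+O(\delta_0))^2\,K\,\mathrm{Var}\,\tilde\Gamma_0+C\lambda^{3/2},
\]
and so $\mathrm{Var}\,\tilde\Gamma_0\le C\lambda^{3/2}$.

By Chebyshev's inequality, it remains to show that every limit point $M$ of $\E\tilde\Gamma_0$, as $(\lambda,z)\to(0,E_1)$, equals $\gamma(E_1)$. We have $\Im M\ge0$, $\|M-\gamma(E_1)\|\le\delta_0$ and $M^{-1}+KM=A-E_1$. So $M$ commutes with $A$. On the eigenspace of $\nu_k$ it satisfies $(M-\gamma_k)(M-\tilde\gamma_k)=0$, where $\tilde\gamma_k$ is the other root. If $\tilde\gamma_k\ne\gamma_k$, the second factor is invertible for small $\delta_0$. Otherwise $\gamma_k$ is real and $M-\gamma_k$ is nilpotent. Its trace is then zero, so its imaginary part vanishes, and a real symmetric nilpotent matrix is zero.
\end{proof}

The first bound in the next claim is related to \cite[Lemma~4.4]{AW}.

\begin{cl}\label{cl:Y}
There are $\kappa=\kappa(\lambda,z)>0$ and constants $b,c_1,C_1>0$, independent of $\theta$ and $\delta$, such that for $u\geq1$
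\[
\PP\{\|Y_0\|>u\kappa\}\le C\lambda^{-1}u^{-b},\qquad\PP\{Y_0\ge\lambda^{C_1}\kappa\}\ge c_1 .
\]
\end{cl}

\begin{proof}
Let $\mathsf y_x=\|Y_x^{1/2}(\Gamma_x+i)^{-1}\|^2$, so that $\mathsf y_x\le\|Y_x\|\le\|\Gamma_x+i\|^2\mathsf y_x$. Let $\kappa$ be a median of $\mathsf y_0$, and put $p(t)=\PP\{\mathsf y_0>t\}$. For a child $x_1$ of the root, \eqref{eq:Y} gives
\[
\mathsf y_0\ge\|Y_{x_1}^{1/2}(\Xi_0-\Gamma_{x_1}-i)^{-1}\|^2\ge(1+\|\Xi_0\|)^{-2}\,\mathsf y_{x_1}.
\]
Here $\Xi_0$ is independent of $\mathsf y_{x_1}$, and $\|\Xi_0\|\le C$ with probability at least $0.9$. Using two children, we get $p(ct)\ge1.8p(t)-p(t)^2\ge1.3p(t)$ for $t\ge\kappa$. So $p(u\kappa)$ decays as a power of $u$. With \eqref{eq:weg}, this gives the first bound.

For the second, take a path of length $Wn_0$. For $1\le l\le W$ choose a side child $y_l$ of $x_{ln_0-1}$. With probability at least $c$, all side children and the endpoint have their matrices within $\delta_0$ of $\gamma$, and $Y_{y_l}\ge\kappa w_lw_l^T$ for some real unit vectors $w_l$. Condition on these matrices, and call the one at the endpoint $\Gamma$.

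Put $\Theta_l=(\Gamma_{x_{ln_0}}\cdots\Gamma_{x_{Wn_0-1}})^{-1}$ and $\Theta_W=1$, so that $\Pi_{y_l}=\Theta_0^{-1}\Theta_l$. If $\mathsf h_l$ is the product of the $l$-th block of $n_0$ transfer matrices, then $\Theta_l^T=(0,1)\,\mathsf h_{l+1}\cdots\mathsf h_W\binom\Gamma1$. So
\[
Q=\det(\Theta_1w_1,\dots,\Theta_Ww_W)
\]
is a polynomial in the potentials on the path.

The stabilizer of the range of $\binom\Gamma1$ in $\Sp(2W,\C)$ acts on it as the full linear group. Hence $Q\ne0$ for some choice of the $\mathsf h_l$ in $\Sp(2W,\C)$. The $B_j$ are close to $\xi(E_1)$ and thus admissible, so $Q\not\equiv0$ by Lemma~\ref{l:gen}. By \eqref{eq:poly}, with conditional probability tending to one, $|Q|\ge\lambda^C$ while $\Theta_0$ and the $\Pi_{y_l}$ are bounded. Then $Y_0\ge\kappa\sum_l\Pi_{y_l}w_lw_l^T\Pi_{y_l}^*\ge\lambda^{C_1}\kappa$.
\end{proof}

We now improve the bound on $\PP(\mathcal E_n)$. Consider the side children $y$ of the vertices $x_j$, $n/2\le j<n$, on a path that realizes $\mathcal E_n$. If one of them has $Y_y\ge\lambda^{C_1}\kappa$, then \eqref{eq:Y} and \eqref{eq:large} give $\|Y_0\|\ge c\theta^{-n}\lambda^{C_1}\kappa$ for large $n$. For a fixed path, the event that none of them does has probability at most $(1-c_1)^{n/2-1}$, and it is independent of $V(x_n)$. Therefore
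\[
\PP(\mathcal E_n)\le C\lambda^{-1-bC_1}\theta^{bn}+C\lambda^{-1}(K\theta^2)^n(1-c_1)^{n/2}.
\]
Take $n=\lceil C_2\log(1/\lambda)\rceil$, with $C_2$ so large that $\lambda^{-1-bC_1}(0.8)^{bn}\le\lambda^2$ and $(1-c_1)^{n/2}\le\lambda^3$. Then fix $\theta\in(K^{-1/2},0.8)$ with $(K\theta^2)^n\le C\lambda^{-1/4}$. This determines $\delta$, and then the neighborhood in Claim~\ref{cl:var}. Now \eqref{eq:boot} gives $\bar F(\delta_0)\le C\lambda^{7/4}\log(1/\lambda)$. This proves \eqref{eq:impl}, and hence Theorem~\ref{thm:conc}.\qed

\section{Proof of Theorem~\ref{thm:weak}}

By Lemma~\ref{l:sub}, the bounds of Theorem~\ref{thm:conc} hold for subcritical solutions.

\begin{cl}\label{cl:rough}
For $\epsilon>0$ and small $\lambda$, we have $\R\setminus S_{-\epsilon}\subset\Omega_\lambda\subset\R\setminus S_\epsilon$.
\end{cl}

\begin{proof}
For $E\notin S_{-\epsilon}$ choose $\theta_0<\theta$ and $s<1$, independent of $E$, with $\|\gamma\|\le\theta_0$ and $K\theta^s<1$. By Theorem~\ref{thm:conc} and Claim~\ref{cl:fm}, $\sum_x\E\|G(0,x)\|^s$ is bounded as $\eta\to0$. Since $Y_0=\eta\sum_xG(0,x)G(0,x)^*$, any limit of the laws of $\Gamma_0$ is a real solution. It is subcritical by \eqref{eq:rbound}.

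Now let $E\in\Omega_\lambda\cap S_\epsilon$. Then $\|\gamma\|\ge1/K+3\epsilon'$, where $\epsilon'>0$ depends only on $\epsilon$. The numbers $|\gamma_k|$ leave a gap of length $\epsilon'/W$ in $[\|\gamma\|-\epsilon',\|\gamma\|]$. Let $P$ be the spectral projection of $\gamma$ above this gap. Every matrix $M$ close enough to $\gamma$ preserves the cone $\|(1-P)w\|\le\|Pw\|$, and satisfies $\|PMw\|\ge(1/K+\epsilon')\|Pw\|$ on it. By Theorem~\ref{thm:conc}, the matrices $\Gamma_{x_0},\dots,\Gamma_{x_n}$ are all this close to $\gamma$ with probability at least $(1-o(1))^{n+1}$ as $\lambda\to0$. Hence $r\ge(1-o(1))(1/K+\epsilon')$, a contradiction.
\end{proof}

It remains to work near a threshold $E_0$. Fix $\theta$ with $K^{-2}<\theta^2<K^{-15/8}$, and a small interval $I$ around $E_0$ on which $\|\gamma\|\le\theta_0<\theta$. Let $E\in I\cap\Omega_\lambda$, let $\mu$ be the subcritical solution, and let $\pi=\mu^{*K}$. The matrices $\gamma=\gamma(E)$ and $\xi=\xi(E)$ are real. All estimates below are uniform in $E$, and $O(\lambda^\infty)$ means $O(\lambda^a)$ for every $a$.

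\subsection{Removing the rare events}
Let $\mathsf F_E(\pi)=(\Phi_{\lambda,E}\pi)^{*K}$. Put $n=\lceil N\log(1/\lambda)\rceil$, where $N$ is a large constant. For $|t|\le\lambda$, let $T$ be the operator $T_1$ for the data $(\lambda,E+t,\mathsf F_{E+t}^n(\pi))$, and let $r_t$ be its leading eigenvalue. Then $r_0=r$.

Thus $\Xi$ is computed by the recursion at energy $E+t$, from at most $CK^n$ independent potentials and boundary values of law $\mu$. Let $\mathcal G$ be the event that these potentials satisfy $\|V\|\le\lambda^{-1/2}$ and that these boundary values are within a small fixed distance of $\gamma$. By Theorem~\ref{thm:conc}, $\PP(\mathcal G^c)=O(\lambda^\infty)$.

On $\mathcal G$, the inequality \eqref{eq:contr}, with $|t|$ added to the bracket, shows that the matrices $k$ levels above the boundary are within $C(\lambda^{1/2}+(K\theta^2)^k)$ of $\gamma$. Since $\partial_t\Gamma_x=\Gamma_x(1+\sum_y\partial_t\Gamma_y)\Gamma_x$, we obtain, uniformly on $\mathcal G$,
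\begin{equation}\label{eq:Delta}
\Delta:=\Xi-\xi=o(1),\qquad\partial_t\Delta=\xi'(E)+o(1).
\end{equation}

Let $\E'$ denote expectation with every step conditioned on $\mathcal G$. For a real $\Gamma$ near $\gamma$, put $a_k(\Gamma)=\E'\|\Pi_{x_k}\|$, where the recursion along the path starts from $\Gamma_{x_k}=\Gamma$.

\begin{lemma}\label{l:comp}
\begin{enumerate}
\item $\limsup_ka_k(\Gamma)^{1/k}\le r_t+O(\lambda^\infty)$.
\item $\|T^k\|\le\lambda^{-C}(k+1)r_t^k$ for all $k$, with $C$ independent of $N$.
\item If $a_k(\gamma)\le C\bar r^k$ for all $k$, then $r_t\le\bar r+O(\lambda^\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Under $\E'$ the matrices $\Gamma_{x_j}$ stay near $\gamma$. So \eqref{eq:cov} gives (1), and also $r_t\ge c$. Lemma~\ref{l:avg} gives $r_t\le1$.

(2) Let $v=(\Gamma,w)$ be any unit covector with $\Gamma\in\mathcal S$, and condition on $\Xi_0,\dots,\Xi_{k-1}$. Write $g_{k+n_0}=g_k\mathsf h$ and $u=(\Gamma+i)^{-1}w$. By \eqref{eq:ward}, there is a unit vector $a$, depending only on $Z_k$, such that
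\[
|g_{k+n_0}v|\ge\tau_k|\langle a,Mu\rangle|,\qquad M=(Z_k+i)\mathcal R(1,n_0)(\Gamma+i).
\]
The product formula for $\mathcal R(1,n_0)$ gives $(M^T)^{-1}=\pm\alpha\mathsf h\beta$, where
\[
\alpha=(Z_k+i)^{-1}(-Z_k,1),\qquad\beta=\binom\Gamma1(\Gamma+i)^{-1}.
\]
These matrices are bounded, and $\alpha\binom{-1}{i}=(1,i)\beta=1$. So they range in a compact set of matrices of rank $W$ for which $\ker\alpha$ and the range of $\beta$ are complex Lagrangian subspaces.

For any such pair, $\alpha\mathsf h\beta$ takes all invertible values as $\mathsf h$ runs over $\Sp(2W,\C)$. Hence, for $B_j$ near $\xi$, Lemma~\ref{l:gen} shows that the numerator of $\langle a,Mu\rangle$ in Cramer's rule is a non-zero polynomial in the potentials on the path. The denominator is bounded with high probability. By \eqref{eq:poly}, $\E|g_{k+n_0}v|\ge\lambda^C\E\tau_k$, and by continuity this holds for all unit covectors. Therefore $\E\tau_k\le\lambda^{-C}r_t^k$.

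On the other hand, integrating the two tail bounds that follow from Lemma~\ref{l:avg} gives
\begin{equation}\label{eq:log}
\E\big[|g_{k+2}v|\,\big|\,\Xi_0,\dots,\Xi_{k-1}\big]\le\frac C\lambda\tau_k\Big(1+\log\frac1{\tau_k}\Big)\le\frac C\lambda\big((k+1)\tau_k+(r_t/2)^k\big).
\end{equation}
This proves (2).

(3) Take $k=\lceil\lambda^{-a}\rceil$ with $a$ fixed, and start from $r_t^{k+2}\le\sup_{|v|=1}\E|g_{k+2}v|$. By Lemma~\ref{l:avg}, the part of $T$ that comes from $\mathcal G^c$ has norm $O(\lambda^\infty)$. By (2), the event that $\mathcal G$ fails in one of the first $k$ steps contributes $k^3r_t^kO(\lambda^\infty)$.

On the complementary event we use \eqref{eq:log}. By \eqref{eq:ward},
\[
|g_k(\gamma,w)|^2=\langle w,\Im(Z_k^{-1}-\gamma)^{-1}w\rangle=\|(\Im Z_k)^{1/2}(1-\gamma Z_k)^{-1}w\|^2 .
\]
Since $(1-\gamma Z_k)(Z_k+i)^{-1}$ is bounded, $\tau_k\le C\|\Pi_{x_k}\|$ for the recursion started from $\gamma$. Thus $r_t^k\le C\lambda^{-1}k\,a_k(\gamma)$. Take $k$-th roots, and recall that $a$ is arbitrary.
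\end{proof}

\subsection{The expansion}
Let $t=0$, and let $\varphi$ be holomorphic near $0$ with values in a Banach space. For large $N$, replacing the boundary values by $\gamma$ changes $\Delta$ by $O(\lambda^4)$ on $\mathcal G$. After this replacement, differentiate the recursion in the coupling constant with the matrices $V$ held fixed.

The $j$-th derivative of $\Gamma_x$ is $\Gamma_x(\sum_y\Gamma_y^{(j)})\Gamma_x$ plus a polynomial in $\Gamma_x$, $V(x)$ and lower derivatives. Since $K\theta^2<1$, Minkowski's inequality and induction on $j$ bound all its moments, uniformly in $n$. The Taylor coefficients of odd order are odd in $V$. So, if $\Delta=\lambda\Delta_1+\lambda^2\Delta_2+\cdots$, then
\begin{equation}\label{eq:taylor}
\E'\varphi(\Delta)=\varphi(0)+\lambda^2\,\E'\big[\varphi'(0)\Delta_2+\tfrac12\varphi''(0)(\Delta_1,\Delta_1)\big]+O(\lambda^4).
\end{equation}

Write $\Gamma_x=\gamma+\lambda\Gamma_{x,1}+\lambda^2\Gamma_{x,2}+\cdots$ and $D_x=V(x)-\sum_y\Gamma_{y,1}$. Then
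\[
\Gamma_{x,1}=-\gamma D_x\gamma,\qquad\Gamma_{x,2}=\gamma\Big(\sum_y\Gamma_{y,2}+D_x\gamma D_x\Big)\gamma .
\]
Put $d_k=\sigma_k^2/(1-K\gamma_1^2\gamma_k^2)$. In the eigenbasis of $A$, up to errors $O(\lambda^2)$,
\begin{equation}\label{eq:mom}
\E'(\Delta_1)_{1k}^2=(1-\gamma_1^2\gamma_k^2)d_k,\qquad
\E'(\Delta_2)_{11}=-\frac{(K-1)\gamma_1^2}{1-K\gamma_1^2}\sum_k\gamma_kd_k .
\end{equation}

In the coordinate $\phi=(1-\Gamma\gamma)^{-1}w$, one step of \eqref{eq:cov} reads
\[
\Gamma^+=(\xi+\Delta-\Gamma)^{-1},\qquad\phi^+=\mathsf M\gamma\phi,\qquad\mathsf M=\big(1+(\gamma^{-1}-\Gamma)^{-1}\Delta\big)^{-1}.
\]
We study it through operators on holomorphic functions, a method due to Ruelle \cite{R}.

\begin{proof}[Proof of \eqref{eq:window}]
By \eqref{eq:taylor}, $\E'\|\phi^+\|\le(\|\gamma\|+C\lambda^2)\|\phi\|$. So Lemma~\ref{l:comp}(3) gives $r\le\|\gamma\|+C\lambda^2$.

For the opposite bound, consider the operator $f\mapsto\E'f(\Gamma^+)\mathsf M\gamma$ on bounded holomorphic row vector functions on a small complex ball around $\gamma$. For $\Delta=0$ it acts as $\gamma$ on the constants. On the functions that vanish at $\gamma$, it then has spectral radius at most $\|\gamma\|^3$. By \eqref{eq:taylor}, the actual operator differs from this one by $O(\lambda^2)$. So it has an eigenvalue of modulus at least $\|\gamma\|-C\lambda^2$. The eigenfunction is non-zero at some real point, and Lemma~\ref{l:comp}(1) gives $r\ge\|\gamma\|-C\lambda^2$.

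Thus $r=\|\gamma(E)\|+O(\lambda^2)$ on $I\cap\Omega_\lambda$. Recall that $Kr<1$ on $\Omega_\lambda$ and that $Kr\to1$ at its boundary. With Claim~\ref{cl:rough}, this shows that $\overline{\Omega_\lambda}$ avoids $S_{C\lambda^2}$ and that $\partial\Omega_\lambda\subset S_{-C\lambda^2}$. Each component of $\R\setminus S_{-C\lambda^2}$ meets $\Omega_\lambda$ by Claim~\ref{cl:rough}, and is therefore contained in it.
\end{proof}

From now on $E_0$ is regular, and $P$ is the projection onto the span of $e_1,\dots,e_m$. For $\phi^\perp\in\ker P$ put $\tilde\phi=\mathsf M\gamma(e_1+\phi^\perp)/\gamma_1$ and $\varrho=\|P\tilde\phi\|$. Let $O$ be a rotation of the range of $P$ that takes $P\tilde\phi/\varrho$ to $e_1$. Choose it analytic in this vector and equal to $1$ at $e_1$, and extend it by the identity on $\ker P$. Define
\[
L_\Delta f(\Gamma,\phi^\perp)=\varrho\,f\big(O\Gamma^+O^T,(1-P)\tilde\phi/\varrho\big).
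\]

For $\Delta=0$ this is composition with $(\Gamma,\phi^\perp)\mapsto((\xi-\Gamma)^{-1},\gamma\phi^\perp/\gamma_1)$. This map strictly contracts a product of small complex balls around $(\gamma,0)$. Continue $\varrho$ and $O$ analytically. Then $L_\Delta$ acts on the bounded holomorphic functions on this product, and depends analytically on small $\Delta$.

The operator $L_0$ has the simple eigenvalue $1$, and the rest of its spectrum lies in a smaller disc. The eigenfunction is constant, and the left eigenvector is evaluation at $(\gamma,0)$. Let $\ell_t$ be the eigenvalue of $L=\E'L_\Delta$ near $1$.

If $m>1$, we are in case (G), and the conditioned law of $\Delta$ is invariant under rotations of the range of $P$. So in all cases $|\gamma_1|^kL^k1=\E'\|P\phi_k\|$ at real points, where $\phi_k$ is the vector after $k$ steps. Here $\|P\phi_k\|\asymp\|\phi_k\|$, and the rotations of the initial vectors $e_1+\phi^\perp$ span $\R^W$. Hence $a_k(\gamma)\asymp(|\gamma_1|\ell_t)^k$, and Lemma~\ref{l:comp} gives
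\begin{equation}\label{eq:rl}
r_t=|\gamma_1(E)|\,\ell_t+O(\lambda^\infty).
\end{equation}

Let $q=(\gamma^{-1}-\gamma)^{-1}$ and $\varphi(\Delta)=(L_\Delta1)(\gamma,0)=\|P(1+q\Delta)^{-1}e_1\|$. Then
\[
\varphi(\Delta)=1-q_1\Delta_{11}+q_1\sum_{k=1}^Wq_k\Delta_{1k}^2+\frac{q_1^2}2\sum_{k=2}^m\Delta_{1k}^2+O(\|\Delta\|^3).
\]
At $t=0$ we have $\|L-L_0\|=O(\lambda^2)$. First order perturbation theory and \eqref{eq:Delta} give
\begin{equation}\label{eq:l}
\ell_0=\E'\varphi(\Delta)+O(\lambda^4),\qquad
\partial_t\ell_t=-q_1\xi_{11}'(E)+o(1)=\frac{\gamma_1}{1-K\gamma_1^2}+o(1).
\end{equation}

At $E_0$ we have $\gamma_1^2=K^{-2}$. There, by \eqref{eq:taylor} and \eqref{eq:mom}, the coefficient of $\lambda^2$ in $\E'\varphi(\Delta)$ is
\[
q_1\sum_kd_k\Big(\frac{\gamma_k}K+q_k\Big(1-\frac{\gamma_k^2}{K^2}\Big)\Big)+\frac{m-1}2\,q_1^2\,\frac{1-K^{-4}}{1-K^{-3}}=\frac{K+1}K\,q_1\mathsf c .
\]
Also $\partial_E\log|\gamma_1|=\gamma_1/(1-K\gamma_1^2)$, which equals $(K+1)q_1/K$ at $E_0$. Hence, for $E\in\Omega_\lambda$ with $E-E_0=O(\lambda^2)$,
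\begin{equation}\label{eq:logKr}
\log(Kr)=\frac{K+1}K\,q_1(E_0)\,\big(E-E_0+\mathsf c\lambda^2\big)+O(\lambda^4).
\end{equation}
So every mobility edge near $E_0$ satisfies \eqref{eq:edge}.

\subsection{Uniqueness of the edge}
We must show that $r$ is strictly monotone in $E$. The error in \eqref{eq:logKr} cannot be differentiated, so we estimate the derivative directly.

\begin{lemma}\label{l:mix}
For measures $\beta$ of mass zero and all $j$, $\|\mathsf P^j\beta\|\le\lambda^{-C}K^{-15j/8}\|\beta\|$.
\end{lemma}

\begin{proof}
Let $\|\cdot\|_*$ be the norm dual to the Lipschitz seminorm on $\mathcal L$. Let $1\le j\le N'\log(1/\lambda)$, with $N'$ fixed. With probability $1-O(\lambda^\infty)$, Claim~\ref{cl:chain} applies to the first $j-1$ steps. Then $\|g_j\Gamma-\hat G(0,0)\|\le C\theta^{2j}\|R_{x_{j-1}}\|$, where $\hat G$ does not depend on $\Gamma\in\mathcal S$. By \eqref{eq:weg}, $\E\,d(g_j\Gamma,g_j\tilde\Gamma)\le Cj\theta^{2j}/\lambda$. Hence $\|\mathsf P^j\beta\|_*\le\lambda^{-2}\theta^{2j}\|\beta\|$.

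Next we show that
\begin{equation}\label{eq:DF}
\|\mathsf P^{n_0}\beta\|\le o(1)\|\beta\|+\lambda^{-C}\|\beta\|_* .
\end{equation}
Condition on matrices $B_j$ near $\xi$. Let $Q$ be the sum of the squares of the maximal minors of the differential of $(\lambda V(x_j))\mapsto g_{n_0}$, in a left invariant frame. It is a non-zero polynomial by Lemma~\ref{l:gen}. By \eqref{eq:poly}, a smooth cutoff to the set $\{Q\ge\lambda^C,\ \lambda\|V(x_j)\|\le1\}$ removes mass $o(1)$.

On this set, the left invariant vector fields on $\Sp$ lift to vector fields of $C^1$ norm at most $\lambda^{-C}$. Integration by parts shows that the remaining part of $\E f(g_{n_0}\Lambda)$ is Lipschitz in $\Lambda$, with constant $\lambda^{-C}\|f\|_\infty$. This proves \eqref{eq:DF}.

Iterating \eqref{eq:DF} gives $\|\mathsf P^j\beta\|\le\lambda^{-C}\theta^{2j}\|\beta\|$ for $j\le N'\log(1/\lambda)$, with $C$ independent of $N'$. For large $N'$, the factor is below $K^{-15j/8}$ at the end of this range. Submultiplicativity gives the lemma.
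\end{proof}

\begin{prop}\label{p:mono}
On $I\cap\Omega_\lambda$, $\ \dfrac{d}{dE}\log r=\dfrac{\gamma_1}{1-K\gamma_1^2}+o(1)$.
\end{prop}

\begin{proof}
Differentiating $\pi=\mathsf F_E(\pi)$ gives $d\pi/dE=\sum_{j\ge0}\beta_j$, where
\[
\beta_j=K^{j+1}\mu^{*(K-1)}*\mathsf P^j(\partial_E\Phi_{\lambda,E})\pi .
\]
The derivative of $\mathsf F_{E+t}^n(\pi)$ at $t=0$ is the sum over $j<n$. By first order perturbation theory, the derivative of $\log r$ in $\pi$ is integration against a bounded function $\psi\ge0$. Therefore
\begin{equation}\label{eq:tail}
\frac d{dE}\log r=\partial_t\log r_t\big|_{t=0}+\sum_{j\ge n}\int\psi\,d\beta_j .
\end{equation}

We first bound $\psi$. For a Borel set $\mathcal B$, replacing $\pi$ by $e^{1_{\mathcal B}}\pi$ changes $T$ by at most $\lambda^{-C}\pi(\mathcal B)$ in norm. By Lemma~\ref{l:comp}(2), $\|(\zeta-T)^{-1}\|\le\lambda^{-C}\zeta(\zeta-r)^{-2}$ for $\zeta>r$. The new leading eigenvalue is at most $e^{K-1}$, so it exceeds $r$ by at most $\lambda^{-C}\pi(\mathcal B)^{1/2}$.

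By H\"older's inequality, $\log r$ is convex along the curve $u\mapsto e^{u1_{\mathcal B}}\pi$. Hence $\int_{\mathcal B}\psi\,d\pi\le\lambda^{-C}\pi(\mathcal B)^{1/2}$. Taking $\mathcal B=\{\psi>u\}$ gives a weak $L^2$ bound, and thus $\|\psi\|_{L^{7/4}(\pi)}\le\lambda^{-C}$.

The measure $\beta_j$ is the derivative of the law $\pi$ when the energy is shifted only at the $K^{j+1}$ vertices of one level. This is a shift of Gaussian variables. So $\beta_j=f_j\pi$, where $f_j$ is a conditional expectation of a centered Gaussian variable of variance at most $CK^j/\lambda^2$. Hence $\|f_j\|_{21}\le CK^{j/2}/\lambda$. Lemma~\ref{l:mix} gives $\|f_j\|_1\le\lambda^{-C}K^{-7j/8}$. By H\"older's inequality,
\[
\Big|\int\psi\,d\beta_j\Big|\le\|\psi\|_{7/4}\,\|f_j\|_1^{2/5}\,\|f_j\|_{21}^{3/5}\le\lambda^{-C}K^{-j/20}.
\]
Here $C$ does not depend on $N$. For large $N$, the sum in \eqref{eq:tail} is therefore $O(\lambda)$.

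Finally, the shift by $t$ multiplies the Gaussian density of each step by a factor $\exp(t\mathsf z-Jt^2/2)$, where $\mathsf z$ is a centered Gaussian variable of variance $J\in[1,\lambda^{-C}]$. By H\"older's inequality, $\log r_t+Jt^2/2$ is convex. Its derivative at $0$ thus lies between its difference quotients with increments $\pm\lambda/J$. By \eqref{eq:rl} and \eqref{eq:l}, both quotients equal $\gamma_1/(1-K\gamma_1^2)+o(1)$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:weak}]
Suppose that $E_0>\nu_1$; the other case is symmetric. Then $\gamma_1<0$, and $r$ is strictly decreasing on each component of $I\cap\Omega_\lambda$. Since $Kr<1$ on $\Omega_\lambda$ and $Kr\to1$ at its boundary, no component of $\Omega_\lambda$ has a right endpoint inside $I$. By \eqref{eq:window}, $\Omega_\lambda$ has exactly one boundary point $E_c(\lambda)$ in $I$. It satisfies \eqref{eq:edge} by \eqref{eq:logKr}.

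Take a critical solution obtained as a limit when $E\downarrow E_c(\lambda)$, and continue it by Lemma~\ref{l:stable}. Along this family $\partial_Er<0$, by Proposition~\ref{p:mono}. So the equation $Kr=1$ defines an analytic curve, and the family is subcritical to its right. Subcritical solutions are unique and $r$ is continuous on $\Omega$, so the curve consists of boundary points of $\Omega_\lambda$. It is therefore the graph of $E_c$.
\end{proof}

\end{document}
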